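\documentclass{article}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bA}{\mathbb A}\newcommand{\bW}{\mathbb W}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}\newcommand{\bD}{\mathbb D}
\newcommand{\sq}{\mathsf q}\newcommand{\st}{\mathsf t}\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}\newcommand{\cW}{\mathcal W}\newcommand{\cR}{\mathcal R}
\newcommand{\fG}{\mathfrak G}\newcommand{\ri}{\mathrm i}\newcommand{\rd}{\mathrm d}
\newcommand{\la}{\lambda}\newcommand{\e}{\varepsilon}\newcommand{\del}{\partial}
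\newcommand{\bma}{\bm a}\newcommand{\bmb}{\bm b}\newcommand{\bme}{\bm e}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\OO}{O}\DeclareMathOperator{\oo}{o}

\title{$\beta$-Nonintersecting Walks with Both Ends Fixed:\\ the Gaussian Free Field on the Cylinder and the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $\beta$-nonintersecting Poisson and Bernoulli walks on a discrete circle, conditioned on their configurations at both ends of a time interval. The Bernoulli bridges are random lozenge tilings with Macdonald weights. For every $\beta>0$, every slope and every aspect ratio, and for arbitrary deterministic boundary heights close to a linear function, we prove that the height function converges to the Gaussian free field with Dirichlet boundary conditions. We also prove a pointwise local limit theorem for the transition probability of the whole configuration. On the torus, the limit is the Gaussian free field plus an independent discrete Gaussian winding. The variance is explicit and takes every positive value as $\beta$ and the density vary. The main step is a pointwise bound for Macdonald polynomials with parameters on the unit circle, which is uniform over the entire spectrum.
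\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{$\beta$-nonintersecting walks on the circle}

Fix $\theta=\beta/2>0$. We place $n$ particles on a circle with $N$ sites, and set
\[
k=N-n,\qquad L=k+\theta n,\qquad \rho_j=\frac{n+1}{2}-j,\qquad S(x)=\sin\frac{\pi x}{L}.
\]
A labelled configuration is an element of
\[
\bA=\{\la\in\bZ^n:\ \la_1\geq\la_2\geq\dots\geq\la_n\geq\la_1-k\}.
\]
Its particles occupy the sites $\ell_j=\la_j+\rho_j$ modulo $N$, and we extend the labels by $\ell_{j+n}=\ell_j-N$. The map
\[
\sR\la=(\la_n+k+1,\la_1+1,\dots,\la_{n-1}+1)
\]
only shifts the labels. Hence $\bW=\bA/\sR$ is the set of $n$-point subsets of the $N$ sites.

The interaction is expressed in the coordinates $x_j=\la_j+\theta\rho_j$. For $I\subset\{1,\dots,n\}$ let $\bme_I$ be its indicator vector, and put
\begin{equation}\label{e:rates}
a_I(\la)=\prod_{i\in I,\ j\notin I}\frac{S(x_i-x_j+\theta)}{S(x_i-x_j)}.
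\end{equation}
These weights are compatible with relabelling. They are positive if $\la+\bme_I\in\bA$ and vanish otherwise \cite[Lemma 3.2]{vDV}. Given $u>0$, we define two Markov processes $\la(t)$, each with a symbol $\varphi$.
\begin{itemize}
\item The \emph{Poisson walk} runs in continuous time, and particle $i$ jumps one step to the right at rate $u\,a_{\{i\}}(\la)$. Its symbol is $\varphi(\vartheta)=ue^{\ri\vartheta}$.
\item The \emph{Bernoulli walk} runs in discrete time, and moves from $\la$ to $\la+\bme_I$ with probability proportional to $u^{|I|}a_I(\la)$. Its symbol is $\varphi(\vartheta)=\log(1+ue^{\ri\vartheta})$.
\end{itemize}
As $L\to\infty$ with $n$ fixed, the first process becomes, up to a time change, the $\beta$-nonintersecting Poisson random walk of \cite{GS,H}. Trajectories of the second are lozenge tilings of a cylinder. For $\beta=2$ the weights \eqref{e:rates} telescope, and the tiling is uniform given its two ends.

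We will see that both walks have the same stationary law $\bm\pi$ on $\bW$, and that the mean number of jumps per unit time does not depend on the configuration. It equals
\[
v=-\ri\sum_{j=1}^n\varphi'(\vartheta_j^0),\qquad \vartheta_j^0=\frac{2\pi\theta\rho_j}{L}.
\]
The height function, with its linear part removed, is
\begin{equation}\label{e:height}
h(x,t)=\max\{j\in\bZ:\ell_j(t)\geq Nx\}+nx-\frac n2-\frac{vt}{N},\qquad x\in\bR/\bZ .
\end{equation}

\subsection{Notations}

Throughout the paper $N\to\infty$, the time horizon is $T$, and
\[
n/N\to\alpha\in(0,1),\qquad T/N\to\tau\in(0,\infty),\qquad u=u_N\to u_\infty\in(0,\infty).
\]
The constants $c,C>0$ do not depend on $N$. We write $|\la|=\sum_j\la_j$ and $\hat f(l)=\int_0^1f(x)e^{2\pi\ri lx}\rd x$. The mean of $h(\cdot,t)$ is $(|\la(t)|-vt)/N$.

The limits involve the following numbers, in which $\varphi$ is taken at $u_\infty$:
\begin{equation}\label{e:const}
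\begin{gathered}
\Lambda=1+(\theta-1)\alpha,\qquad \vartheta_*=\frac{\pi\theta\alpha}{\Lambda},\qquad K=\frac{\Lambda^2}{\theta},\\
\sigma=-\frac{\Re\varphi'(\vartheta_*)}{\Lambda},\qquad
b=\frac{\Im\varphi'(\vartheta_*)}{\Lambda}+\frac{\theta-1}{\pi\theta}\Im\varphi(\vartheta_*),\qquad \omega=\sigma-\ri b .
\end{gathered}
\end{equation}
Note that $\vartheta_*\in(0,\pi)$ and $\sigma>0$. In the complex coordinate $x-bs+\ri\sigma s$, the Dirichlet energy is
\begin{equation}\label{e:energy}
\mathcal E(f)=\int_0^\tau\!\!\int_0^1\Big(\sigma(\del_xf)^2+\sigma^{-1}(\del_sf+b\,\del_xf)^2\Big)\rd x\,\rd s .
\end{equation}
We denote by $\fG$ the Gaussian free field with Cameron--Martin norm $\mathcal E^{1/2}$ on the cylinder $(\bR/\bZ)\times(0,\tau)$, with zero boundary values. We denote by $\fG^{\rm per}$ the corresponding field on the torus $(\bR/\bZ)\times(\bR/\tau\bZ)$, defined modulo constants.

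We write $h\Rightarrow X$ if the integrals $\int g_i(x)h(x,t_i)\rd x$ converge jointly in law to $\int g_i(x)X(x,s_i)\rd x$, for all smooth $g_1,\dots,g_r$ and all times with $t_i/N\to s_i$, where $0<s_1<\dots<s_r<\tau$.

\subsection{Main results}

Let $\bma,\bmb\in\bA$ be deterministic configurations, depending on $N$. Let $f_0^N$ and $f_1^N$ be the functions $h(\cdot,0)$ and $h(\cdot,T)$ determined by $\la(0)=\bma$ and $\la(T)=\bmb$.

\begin{assumption}\label{a:flat}
There is a constant $A$ such that, for $i=0,1$ and all $l\in\bZ$,
\[
\|f_i^N\|_\infty\leq N^{1/8},\qquad |\hat f_i^N(l)|\leq A(1+|l|)^A .
\]
Moreover, $\hat f_i^N(l)\to\hat f_i(l)$ for every $l$, where $f_0,f_1$ are distributions on the circle.
\end{assumption}

Any boundary heights within a bounded distance of the linear function satisfy this along subsequences. Nothing is required of their microscopic pattern. The law of a bridge does not depend on $u$, so we may choose $u$ with $vT=|\bmb|-|\bma|$. Every non-degenerate slope is covered in this way.

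\begin{theorem}\label{t:bridge}
Fix $\beta>0$ and suppose Assumption \ref{a:flat} holds. For the Poisson or the Bernoulli walk conditioned on $\la(0)=\bma$ and $\la(T)=\bmb$,
\[
h\ \Rightarrow\ \mathfrak h+\sqrt{K/\pi}\;\fG ,
\]
where $\mathfrak h$ is the extension of $f_0,f_1$ to the cylinder that is harmonic for \eqref{e:energy}.
\end{theorem}

The event on which we condition prescribes the position of every particle. The next theorem gives its probability up to a factor $1+\oo(1)$. Let $r_l=e^{-2\pi l\omega\tau}$, and define
\begin{gather*}
\mathfrak g(y)=\frac{1}{\sqrt{2K\sigma\tau}}\exp\Big(-\frac{\pi y^2}{2K\sigma\tau}\Big),\\
\mathcal M(f_0,f_1)=\prod_{l\geq1}\frac{1}{1-|r_l|^2}\exp\bigg\{\frac{4\pi^2l}{K}\Big(|\hat f_1(l)|^2-\frac{|\hat f_1(l)-r_l\hat f_0(l)|^2}{1-|r_l|^2}\Big)\bigg\}.
\end{gather*}

\begin{theorem}\label{t:LLT}
Fix $\beta>0$ and suppose Assumption \ref{a:flat} holds. As functions of $w\in\bZ$,
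\[
\frac{\bP(\la(T)=\sR^w\bmb\mid\la(0)=\bma)}{\bm\pi(\bmb)}\ \longrightarrow\ \mathfrak g\big(w+\hat f_1(0)-\hat f_0(0)\big)\,\mathcal M(f_0,f_1)\qquad\text{in }\ell^1(\bZ).
\]
\end{theorem}

In particular, if the final configuration is prescribed only as a set of sites, the winding $w$ is asymptotically a discrete Gaussian. Given $w$, Theorem \ref{t:bridge} applies with $f_1+w$ in place of $f_1$.

For the torus we take all trajectories with $\la(T)=\sR^W\la(0)$ for some $W\in\bZ$. Each is weighted by its probability given its starting point, and the starting point is summed over $\bW$. Let $Z_N$ be the total weight.

\begin{theorem}\label{t:torus}
Fix $\beta>0$, and suppose $vT/N-w_N\to\chi$ for some integers $w_N$. Then
\[
Z_N\ \longrightarrow\ \sum_{w\in\bZ}\mathfrak g(w-\chi)\ \prod_{l\geq1}|1-r_l|^{-2}.
\]
Under the normalized weights, the following hold jointly. The variable $W-w_N$ converges to the law on $\bZ$ proportional to $\mathfrak g(w-\chi)$. Modulo constants,
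\[
h(x,t)-\Big(W-\frac{vT}{N}\Big)\frac tT\ \Rightarrow\ \sqrt{K/\pi}\;\fG^{\rm per}.
\]
The two limits are independent.
\end{theorem}

\begin{remark}
The constant $K=(1-\alpha+\theta\alpha)^2/\theta$ equals $1$ for $\beta=2$. It is invariant under $(\theta,\alpha)\mapsto(1/\theta,1-\alpha)$, and its range is all of $(0,\infty)$. So these integer-valued height functions realize every multiple of the free field, however small.
\end{remark}

\begin{remark}
Assumption \ref{a:flat} forces the limit shape to be a plane. We do not treat macroscopically curved boundary data or frozen regions. The analogue of the Kenyon--Okounkov conjecture for such data and $\beta\neq2$ is not settled here.
\end{remark}

\subsection{Related results}

Huang \cite{H} proved that the $\beta$-nonintersecting Poisson walks on the line, started from general initial data and left free at the final time, have Gaussian free field fluctuations. Gorin and Huang \cite{GH} extended the method to a large class of Markov chains with explicit transition probabilities, including Macdonald dynamics. The Nekrasov equations give central limit theorems for discrete $\beta$-ensembles \cite{BGG,BoGG}, and have multi-level versions for corners processes \cite{DK}. All these methods start from an explicit formula for the transition probabilities or the marginals. Pinning the walk at a second general configuration multiplies the rates by ratios of transition probabilities, for which no product formula is available when $\beta\neq2$. To our knowledge, Theorem \ref{t:bridge} is the first fluctuation theorem for the discrete walks at general $\beta$ in which the microscopic arrangement is arbitrary at both ends.

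Much more is known at $\beta=2$. For simply connected domains see \cite{KO,K,P,H2}. Discrete Gaussian components were identified on the torus in \cite{BdT,D} and on the cylinder in \cite{ARV}. Among non-determinantal height functions, the free field limit has been proved for weakly interacting dimers \cite{GMT}, and recently for the six-vertex model \cite{DKLM,ADHLM,O1} and for Lipschitz functions \cite{O2}. Those models have short range interactions, unlike \eqref{e:rates}.

The transition operators of our walks are the Hamiltonians of the compactified Ruijsenaars--Schneider system, which van Diejen and Vinet \cite{vDV} diagonalized. Reading a free boson off the low-lying spectrum is a standard idea in physics \cite{Ha}. It was applied to the Calogero--Sutherland model in \cite{KY}. Our computation of stationary moments is close to the use of Jack polynomials in \cite{JM}. The operator in Section \ref{s:low} is the free field form of the Macdonald operator \cite{AMOS,Sh}, applied to two alphabets as for the Jack--Laurent functions \cite{SV}. Its triangular form resembles the one defining generalized Macdonald functions \cite{Oh}.

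The low-lying spectrum alone says nothing about a fixed configuration. Its stationary probability is exponentially small, so a priori the high eigenfunctions could be exponentially large there. The new ingredient is Proposition \ref{p:bound}, which excludes this.

\subsection{Organization of the paper}

Section \ref{s:spec} diagonalizes the walks and estimates their eigenvalues. Section \ref{s:eig} proves the pointwise bound on the eigenfunctions. Low degrees are handled by a triangular form of the Macdonald operator, and high degrees by a Cauchy identity between particles and holes. Section \ref{s:clt} deduces the three theorems.

\section{Spectrum of the walks}\label{s:spec}

\subsection{Macdonald polynomials}

Write $\sq^x=e^{2\pi\ri x/L}$ and $\st=\sq^\theta$. Let $P_\mu$ be the monic Macdonald polynomial with parameters $(\sq,\st)$. It is extended to negative $\mu$ by $P_{\mu+(1^n)}=z_1\cdots z_nP_\mu$. Our reference is \cite[Chapter VI]{M}. For a partition $\nu$, with arm and leg lengths $a_\Box$ and $l_\Box$, put
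\[
B_\nu=\prod_{\Box\in\nu}\frac{S(a_\Box+\theta l_\Box+\theta)}{S(a_\Box+\theta l_\Box+1)},\qquad
R_\nu=\prod_{(i,j)\in\nu}\frac{S(\theta(n-i+1)+j-1)}{S(\theta(n-i)+j)}.
\]
Suppose $\nu$ has at most $n$ rows and $k$ columns. Then all these sines are positive. Since the integral forms are polynomial in the parameters, the symmetric functions $P_\nu(\cdot;\sq,\st)$ and $P_{\nu'}(\cdot;\st,\sq)$ are regular at our values. Their coefficients are real, because inverting both parameters does not change them.

We use the following result. For $\la\in\bA$ let
\[
\Delta(\la)=\prod_{i<j}\frac{S(x_i-x_j)}{S(\theta(j-i))}\prod_{r=0}^{\la_i-\la_j-1}\frac{S(r+\theta(j-i+1))}{S(r+1+\theta(j-i-1))}.
\]

\begin{theorem}[{\cite[Section 4]{vDV}}]\label{t:vDV}
Give $\bA/\bZ(1^n)$ the probability measure proportional to $\Delta$. The functions $\la\mapsto P_\mu(\sq^{x_1-|\la|/n},\dots,\sq^{x_n-|\la|/n})$, for $\mu\in\bA/\bZ(1^n)$, form an orthogonal basis. Their squared norms are $P_\mu(\sq^{\theta\rho})^2/\Delta(\mu)$.
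\end{theorem}

By Macdonald's evaluation formula, the squared norm equals
\begin{equation}\label{e:norm}
\|P_\mu\|^2=\prod_{i<j}\mathcal N_{j-i}(\mu_i-\mu_j),\qquad
\mathcal N_d(m)=\prod_{r=0}^{m-1}\frac{S(r+\theta d+\theta)\,S(r+\theta d+1-\theta)}{S(r+\theta d)\,S(r+\theta d+1)}.
\end{equation}
For a partition $\nu$ in the $n\times k$ box, this product can be rewritten as
\begin{equation}\label{e:norm2}
\|P_\nu\|^2=R_\nu/B_\nu,
\end{equation}
see \cite[VI.9]{M}.

The functions in Theorem \ref{t:vDV} are eigenfunctions of the gap process. So $\Delta$ is the stationary weight of that irreducible process, and is therefore invariant under $\sR$. We let $\bm\pi$ be the probability measure on $\bW$ proportional to $\Delta$.

To obtain eigenfunctions on $\bW$, set $\gamma=(\theta-1)/N$ and
\[
y_j(\la)=\la_j+\theta\rho_j+\gamma|\la|,\qquad z_j(\la)=\sq^{\,y_j(\la)}.
\]
We have $|\sR\la|=|\la|+N$ and $y(\sR\la)=(y_n+L,y_1,\dots,y_{n-1})$. Hence the set $z(\la)$ depends only on the class of $\la$ in $\bW$. Also $z_1\cdots z_n=e^{2\pi\ri|\la|/N}$.

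\begin{proposition}\label{p:basis}
The functions $\psi_\mu(\la)=P_\mu(z(\la))/\|P_\mu\|$ depend only on the class of $\mu$ in $\bW$, and form an orthonormal basis of $L^2(\bW,\bm\pi)$. Moreover,
\begin{equation}\label{e:eigen}
\sum_{|I|=r}a_I(\la)\psi_\mu(\la+\bme_I)=e_r(z(\mu))\,\psi_\mu(\la),\qquad 0\leq r\leq n .
\end{equation}
\end{proposition}

\begin{proof}
By homogeneity, $P_\mu(z(\la))=\sq^{\gamma|\la||\mu|}P_\mu(\sq^{\la+\theta\rho})$. So \eqref{e:eigen} is the eigenvalue equation of the Macdonald operators. Macdonald's symmetry reads
\[
\frac{P_\mu(z(\la))}{P_\mu(z(0))}=\frac{P_\la(z(\mu))}{P_\la(z(0))},
\]
with positive denominators. Hence $P_{\sR\mu}(z(\cdot))$ is a positive multiple of $P_\mu(z(\cdot))$.

Rotating the configuration by one site multiplies $\psi_\mu$ by $e^{2\pi\ri|\mu|/N}$. So $\psi_\mu$ and $\psi_{\mu'}$ are orthogonal unless $|\mu|\equiv|\mu'|$ modulo $N$. In that case we can choose representatives with $|\mu|=|\mu'|$. Then $\psi_\mu\bar\psi_{\mu'}$ depends only on the gaps, and Theorem \ref{t:vDV} gives orthonormality. There are $|\bW|$ functions, so they form a basis.
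\end{proof}

Taking $\mu=0$ in \eqref{e:eigen} gives the formula for $v$. The orthogonality of the other eigenfunctions to the constants shows that $\bm\pi$ is stationary.

\subsection{Eigenvalues}

For $\kappa\in\bR$ we introduce the twisted semigroup
\[
\sT_t^\kappa F(\la)=\bE_\la\Big[e^{\ri\kappa(|\la(t)|-|\la(0)|-vt)/N}F(\la(t))\Big].
\]
By \eqref{e:eigen}, $\psi_\mu$ is an eigenfunction with eigenvalue
\begin{equation}\label{e:ev}
\zeta_t^\kappa(\mu)=\exp\Big\{t\sum_{j=1}^n\big(\varphi(\vartheta_j+\kappa/N)-\varphi(\vartheta_j^0)\big)-\frac{\ri\kappa vt}{N}\Big\},\qquad \vartheta_j=\frac{2\pi y_j(\mu)}{L}.
\end{equation}

Each class in $\bW$ has exactly one representative $\mu$ with all $\vartheta_j\in(-\pi,\pi]$. We index eigenfunctions by this representative. Put $m=\mu_{\lceil n/2\rceil}$ and write
\[
\mu=(m^n)+[\mu^+,\mu^-],\qquad [\mu^+,\mu^-]=(\mu_1^+,\mu_2^+,\dots,0,\dots,-\mu_2^-,-\mu_1^-).
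\]
Here $\mu^\pm$ are partitions with at most $n/2$ rows. We call $\deg\mu=|\mu^+|+|\mu^-|$ the degree. It is at most $nk$. Every fixed triple $(m,\mu^+,\mu^-)$ occurs once $N$ is large.

\begin{proposition}\label{p:ev}
Fix $\kappa$, and let $t/N\to s>0$.

(i) For all $\mu\in\bW$ we have $|\zeta_t^\kappa(\mu)|\leq Ce^{-c(m^2+\deg\mu)}$.

(ii) For fixed $(m,\mu^+,\mu^-)$,
\[
e^{-2\pi\ri mvt/N}\zeta_t^\kappa(\mu)\ \longrightarrow\ \exp\Big\{-2\pi s\big(\omega|\mu^+|+\bar\omega|\mu^-|\big)-\frac{sK\sigma}{2\pi}(2\pi m+\kappa)^2\Big\}.
\]
\end{proposition}

\begin{proof}
(i) The function $g=\Re\varphi$ is even, and $g'<0$ on $(0,\pi)$. Let $\vartheta^{(N)}=\pi\theta n/L$, which tends to $\vartheta_*$, and fix $\vartheta'\in(\vartheta_*,\pi)$. On $[-\pi,\pi]$ define
\[
G(\vartheta)=\max\{g(\vartheta),g(\vartheta')\}-g(\vartheta^{(N)})+c\big(\vartheta^2-(\vartheta^{(N)})^2\big),
\]
and extend it periodically. For $c$ small, $G\geq0$ on $[-\vartheta^{(N)},\vartheta^{(N)}]$ and $G\leq0$ on the rest of the circle.

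The arcs of length $2\pi\theta/L$ centered at the points $\vartheta_j+\kappa/N$ do not overlap. The arcs centered at the points $\vartheta_j^0$ tile $[-\vartheta^{(N)},\vartheta^{(N)}]$. So the integral of $G$ over the first family is at most its integral over the second. The function $G$ is Lipschitz, and is uniformly $C^2$ away from three points. The midpoint rule therefore gives
\[
\sum_jG(\vartheta_j+\kappa/N)\leq\sum_jG(\vartheta_j^0)+C/N .
\]
The shift by $\kappa/N$ moves only $\OO(1)$ angles out of $[-\pi,\pi]$. Hence
\[
\sum_j\big(g(\vartheta_j+\kappa/N)-g(\vartheta_j^0)\big)\leq-c\sum_j\big((\vartheta_j+\kappa/N)^2-(\vartheta_j^0)^2\big)+C/N .
\]
Since $\sum_j\rho_j=0$, the sum on the right equals
\[
\Big(\frac{2\pi}{L}\Big)^2\bigg(2\theta\sum_j\rho_j\mu_j+\sum_j\Big(\mu_j+\gamma|\mu|+\frac{\kappa L}{2\pi N}\Big)^2\bigg).
\]
Chebyshev's sum inequality gives $\sum_j\rho_j\mu_j=\sum_i\rho_i(\mu_i^++\mu_i^-)\geq(n/4)\deg\mu$. By Cauchy--Schwarz, the second sum is at least $n(L/N)^2(|\mu|/n+\kappa/2\pi)^2$. Finally, $(m-|\mu|/n)^2\leq(\deg\mu/n)^2\leq C\deg\mu$. This proves (i).

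(ii) We have $\vartheta_j+\kappa/N=\vartheta_j^0+\delta+(2\pi/L)[\mu^+,\mu^-]_j$, where
\[
\delta=\frac{2\pi m+\kappa}{N}+\frac{2\pi\gamma}{L}\big(|\mu^+|-|\mu^-|\big).
\]
Note that $\varphi(-\vartheta)=\overline{\varphi(\vartheta)}$. Taylor expansion shows that the sum in \eqref{e:ev} is
\[
\ri v\delta+\frac{\delta^2}{2}\sum_j\varphi''(\vartheta_j^0)+\frac{2\pi}{L}\Big(|\mu^+|\varphi'(\vartheta_*)+|\mu^-|\overline{\varphi'(\vartheta_*)}\Big)+\oo(1/N).
\]
By Riemann sums,
\[
\frac vN\to\frac{\Lambda}{\pi\theta}\Im\varphi(\vartheta_*),\qquad \frac1N\sum_j\varphi''(\vartheta_j^0)\to\frac{\Lambda}{\pi\theta}\Re\varphi'(\vartheta_*)=-\frac{K\sigma}{\pi}.
\]
Substituting these and using \eqref{e:const} gives (ii).
\end{proof}

\subsection{Height function and power sums}

Write $p_l=\sum_jz_j(\la)^l$ for $l\neq0$. We compare these power sums with the height function $h$ of the configuration $\la$. Define the displacements $\delta_j$ by $\ell_j=|\la|/n+N\rho_j/n+\delta_j$, and let $\|\delta\|=\max_j|\delta_j|$. With $\upsilon_j=|\la|/(nN)+\rho_j/n$, a direct computation gives
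\begin{equation}\label{e:displ}
\frac{\ell_j}{N}=\upsilon_j+\frac{\delta_j}{N},\qquad \frac{y_j}{L}=\upsilon_j+\frac{\delta_j}{L}.
\end{equation}
The points $\upsilon_j$ are equally spaced on $\bR/\bZ$. Recall that the discrepancy of a finite set on the circle is the largest deviation of the number of its points in an arc from the proportional share of that arc. By \eqref{e:displ}, the three quantities $\|\delta\|$, $\max h-\min h$, and the discrepancy of $z(\la)$ bound one another up to additive and multiplicative constants.

Let $g$ be smooth with mean zero, and let $G$ be its primitive with mean zero. Then $\int gh=\sum_jG(\ell_j/N)$. Expanding to second order in \eqref{e:displ}, we get
\begin{equation}\label{e:hp}
\int gh=\frac LN\sum_jG\Big(\frac{y_j}{L}\Big)+\OO_g\Big(\frac{1+\|\delta\|^2}{N}\Big),\qquad
2\pi\ri l\,\hat h(l)=\frac LNp_l+\OO\Big(\frac{l^2(1+\|\delta\|^2)}{N}\Big).
\end{equation}
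In the second formula, we use $\sum_je^{2\pi\ri l\upsilon_j}=0$ for $0<|l|<n$, and the trivial bound $n$ for larger $|l|$.

Consequently, under Assumption \ref{a:flat}, both $\bma$ and $\bmb$ satisfy
\begin{equation}\label{e:flat}
\text{the discrepancy of $z$ is at most }CN^{1/8},\qquad |p_l|\leq C|l|^C\quad\text{for all }l\neq0.
\end{equation}
Moreover, their power sums converge to $2\pi\ri l\hat f_0(l)/\Lambda$ and $2\pi\ri l\hat f_1(l)/\Lambda$ respectively.

\section{Pointwise bounds for the eigenfunctions}\label{s:eig}

Let $\Gamma$ be the law of independent centered complex Gaussians $\xi_l$, $l\geq1$, with $\bE|\xi_l|^2=l/\theta$, and set $\xi_{-l}=\bar\xi_l$. We identify $p_l$ with $\xi_l$, and write $\del_l=\del/\del p_l$. The Wick map
\[
\cW_\infty=\exp\Big(-\sum_{l\geq1}\frac l\theta\,\del_l\del_{-l}\Big)
\]
sends monomials to products of complex Hermite polynomials. Take the product of the Jack functions indexed by $\mu^+$ in the variables $(p_l)_{l\geq1}$ and by $\mu^-$ in the variables $(p_{-l})_{l\geq1}$, normalized in the Jack scalar product. Let $\Psi_{\mu^+,\mu^-}$ be its image under $\cW_\infty$. These functions form an orthonormal basis of $L^2(\Gamma)$.

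This section proves the following two statements.

\begin{proposition}\label{p:bound}
Suppose the configurations $\la=\la^N$ satisfy \eqref{e:flat}. For every $\e>0$ there is a constant $C_\e$, independent of $N$, such that
\[
|\psi_\mu(\la)|\leq C_\e e^{\e\deg\mu}\qquad\text{for all }\mu\in\bW .
\]
\end{proposition}

\begin{proposition}\label{p:limit}
For fixed $(m,\mu^+,\mu^-)$, the function $\psi_\mu$ equals $e^{2\pi\ri m|\la|/N}$ times a polynomial in the power sums. This polynomial has degree at most $\deg\mu$, where $p_{\pm l}$ has degree $l$, and it converges coefficientwise to $\Psi_{\mu^+,\mu^-}$.
\end{proposition}

The factor $(z_1\cdots z_n)^m$ has modulus one, so we may work with $\mu=[\mu^+,\mu^-]\in\bA$. We write $M=\deg\mu$ and assume $M\geq1$. We may also assume that $N$ is large, depending on $\e$.

\subsection{Low degrees}\label{s:low}

In this subsection $M\leq N^{9/10}$. Let $\cR=\bC[p_1,p_2,\dots]\otimes\bC[p_{-1},p_{-2},\dots]$, truncated to degree at most $M$. For $1\leq l\leq M$, the number $\chi_l=S(l)/S(\theta l)$ equals $1/\theta+\oo(1)$. We give $\cR$ the Hermitian product in which $\|1\|_\cR=1$ and the adjoint of $p_{\pm l}$ is $l\chi_l\del_{\pm l}$.

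On each homogeneous component this agrees with the Macdonald scalar product up to a constant phase. Therefore the products $P_{\nu^+}\otimes P_{\nu^-}$ are orthogonal, with squared norms $(B_{\nu^+}B_{\nu^-})^{-1}$. Since $\sum_{l\neq0}|l|p_l\del_l$ is the degree operator, we have
\begin{equation}\label{e:der}
\|\del_{\pm l}\|\leq C\sqrt M/l .
\end{equation}

\emph{Step one: a triangular form of the Macdonald operator.} Define
\begin{align*}
E^+(w)&=\exp\sum_{l\geq1}\frac{1-\st^{-l}}{l}\,p_l\,w^{-l},& V^+(w)&=\exp\sum_{l\geq1}(\sq^l-1)w^l\del_l,\\
E^-(w)&=\exp\sum_{l\geq1}\frac{1-\st^{l}}{l}\,p_{-l}\,w^{l},& V^-(w)&=\exp\sum_{l\geq1}(\sq^{-l}-1)w^{-l}\del_{-l}.
\end{align*}
The function $\prod_j(\st w-z_j)/(w-z_j)$ equals $\st^nE^+(w)$ for large $w$, and $E^-(w)$ for small $w$. Replacing $z_i$ by $\sq z_i$ acts on polynomials in the power sums as $V^+(z_i)V^-(z_i)$. Summing residues at $w=z_1,\dots,z_n$, we find that the operator
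\[
(\st-1)\sum_{i=1}^n\prod_{j\neq i}\frac{\st z_i-z_j}{z_i-z_j}\,T_{\sq,z_i}
\]
is induced by $\bD=\CT_w\big[(\st^nE^+-E^-)V^+V^-\big]$ on $\cR$. Here $\CT_w$ is the constant term in $w$.

Put
\[
c_l=l\,\frac{1-\sq^{-l}}{1-\st^{-l}},\qquad \cW=\exp\Big(-\sum_{l=1}^M c_l\,\del_l\del_{-l}\Big).
\]
Then $|c_l|=l\chi_l$ and $\cW^{-1}p_{\pm l}\cW=p_{\pm l}+c_l\del_{\mp l}$. The choice of $c_l$ gives $\cW^{-1}E^+\cW=E^+(V^-)^{-1}$. It also gives $\cW^{-1}E^-\cW\,V^+=E^-Y$, where
\[
Y(w)=\exp\sum_{l\geq1}(\sq^l-1)\big(1-(\st/\sq)^l\big)w^l\del_l=\sum_{i\geq0}Y_iw^i .
\]
Let $\eta^+_0=\CT_w[E^+V^+]$, and let $\eta_i^-$ be the coefficient of $w^{-i}$ in $E^-V^-$. We obtain
\begin{equation}\label{e:tri}
\cW^{-1}\bD\,\cW=\bD_0-\sum_{i\geq1}Y_i\otimes\eta_i^-,\qquad \bD_0=\st^n\eta_0^+\otimes1-1\otimes\eta_0^- .
\end{equation}

The operators $\eta_0^\pm$ are Macdonald operators in one alphabet:
\begin{equation}\label{e:eta}
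\eta_0^\pm P_\nu=\Big(1+(\st^{\pm1}-1)\sum_i(\sq^{\pm\nu_i}-1)\st^{\mp i}\Big)P_\nu .
\end{equation}
So $\bD_0$ is diagonal in the basis $P_{\nu^+}\otimes P_{\nu^-}$, with eigenvalues
\[
e(\nu)=(\st-1)\st^{(n-1)/2}\sum_{j=1}^n\sq^{\,\nu_j+\theta\rho_j},\qquad \nu=[\nu^+,\nu^-].
\]
The $i$-th term of the sum in \eqref{e:tri} lowers the degree in each alphabet by $i$.

\emph{Step two: estimates.} Let $\mathcal S$ be the span of the $P_{\nu^+}\otimes P_{\nu^-}$ with $\nu^\pm\subset\mu^\pm$. Every $\del_l$ is a skewing operator, so it preserves $\mathcal S$ \cite[VI.7]{M}. Hence $\cW$ and the $Y_i$ preserve $\mathcal S$. So does $\eta_i^-$, because
\begin{equation}\label{e:comm}
\eta_i^-=\frac{i}{1-\st^i}\,[\del_{-i},\eta_0^--1].
\end{equation}

For $\nu^\pm\subset\mu^\pm$, each box of $\mu^\pm/\nu^\pm$ moves one of the points $\sq^{\nu_j+\theta\rho_j}$ away from $1$, by the angle $2\pi/L$. This happens within $\oo(1)$ of $e^{\pm\ri\vartheta_*}$, so it lowers the real part of the point by at least $c/N$. Therefore
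\begin{equation}\label{e:gap}
|e(\mu)-e(\nu)|\geq cN^{-2}\big(M-|\nu^+|-|\nu^-|\big).
\end{equation}

By \eqref{e:eta} we have $\|\eta_0^--1\|\leq CM/N^2$. With \eqref{e:der} and \eqref{e:comm} this gives $\|\eta_i^-\|\leq CM^{3/2}/N$ for $1\leq i\leq M$. The $l$-th term in the exponent of $Y$ has norm at most $Cl\sqrt M/N^2$. Hence $\sum_{i\geq1}e^{-\e i}\|Y_i\|\leq C_\e\sqrt M/N^2$, and
\begin{equation}\label{e:pert}
\sum_{i\geq1}e^{-\e i}\|Y_i\otimes\eta_i^-\|\leq C_\e M^2/N^3 .
\end{equation}

\emph{Step three: the eigenvector.} Let $F_0=P_{\mu^+}\otimes P_{\mu^-}$. Define $F_j\in\mathcal S$, of degree $M-2j$, recursively by
\[
(\bD_0-e(\mu))F_j=\sum_{i=1}^j(Y_i\otimes\eta_i^-)F_{j-i}.
\]
This is solvable by \eqref{e:gap}. We claim that
\begin{equation}\label{e:rep}
P_\mu(z)=\Big(\cW\sum_{j\geq0}F_j\Big)(z).
\end{equation}
By \eqref{e:tri}, the right side is an eigenfunction of the Macdonald operator with eigenvalue $e(\mu)$. It equals $P_{\mu^+}(z)P_{\mu^-}(z^{-1})$ plus multiples of $P_{\nu^+}(z)P_{\nu^-}(z^{-1})$ with $\nu^\pm\subsetneq\mu^\pm$. So it is the monomial symmetric polynomial of $\mu$ plus terms that are lower in dominance order. For generic parameters these properties characterize $P_\mu$. Both sides of \eqref{e:rep} are rational in the parameters and regular at our values, so the claim follows.

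Put $\Sigma_J=\sum_{j\leq J}e^{-\e j}\|F_j\|_\cR$ and $\varpi=C_\e M^2/N$, with $C_\e$ large. Then \eqref{e:gap} and \eqref{e:pert} give $\Sigma_j\leq(1+\varpi/j)\Sigma_{j-1}$. Therefore
\begin{equation}\label{e:sum}
\sum_{j\geq0}e^{-\e j}\|F_j\|_\cR\leq(eM)^{\varpi}\,\|F_0\|_\cR .
\end{equation}

\emph{Step four: normalization.} We show that
\begin{equation}\label{e:norm3}
\|P_\mu\|=(1+\oo(1))\,\|F_0\|_\cR .
\end{equation}
By \eqref{e:norm},
\[
\frac{\|P_\mu\|^2}{\|P_{\mu^+}\|^2\|P_{\mu^-}\|^2}=\prod_{i,j}\frac{\mathcal N_{n+1-i-j}(\mu_i^++\mu_j^-)}{\mathcal N_{n+1-i-j}(\mu_i^+)\,\mathcal N_{n+1-i-j}(\mu_j^-)},
\]
where $i$ and $j$ run over the rows of $\mu^+$ and $\mu^-$. The right side consists of $\OO(M^2)$ of the four-sine factors in \eqref{e:norm}. All their arguments are $\theta n+\OO(M)$. In each factor the two upper arguments have the same sum as the two lower ones, so the factor is $1+\OO(N^{-2})$. The ratio is thus $1+\oo(1)$. Also $R_{\mu^\pm}=1+\OO(M/N)$. Now \eqref{e:norm2} gives \eqref{e:norm3}.

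\begin{proof}[Proof of Proposition \ref{p:limit}]
For fixed $M$ we have $\varpi\to0$. So \eqref{e:sum} gives $F_j\to0$ for $j\geq1$. Moreover, $c_l\to l/\theta$, and the Macdonald functions converge to the Jack functions. The claim follows from \eqref{e:rep} and \eqref{e:norm3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bound} for $M\leq N^{9/10}$]
We first bound the linear functional $F\mapsto(\cW F)(z(\la))$ on $\cR$. The normalized monomials form an orthonormal basis of $\cR$, and the functional factorizes over $l$. Let $H_{a,a'}$ be its value on the normalized monomial $p_l^ap_{-l}^{a'}$. Put $X=p_l(z(\la))/\sqrt{l\chi_l}$ and $\varsigma=c_l/|c_l|$. Then
\[
\sum_{a,a'\geq0}H_{a,a'}\frac{w^aw'^{a'}}{\sqrt{a!\,a'!}}=\exp\big(wX+w'\bar X-\varsigma ww'\big).
\]
Replace $(w,w')$ by $\sqrt r\,(w,w')$ with $0<r<1$, and integrate the squared modulus against the standard Gaussian measure on $\bC^2$. The resulting real quadratic form has eigenvalues $1\pm r$, each twice. Thus
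\[
\sum_{a,a'}r^{a+a'}|H_{a,a'}|^2\leq\frac{1}{1-r^2}\exp\Big(\frac{2r|X|^2}{1-r}\Big).
\]
Take $r=e^{-\e l}$ and multiply over $l\leq M$. By \eqref{e:flat} the product is at most $C_\e$. So for $F$ homogeneous of degree $D$,
\[
|(\cW F)(z(\la))|\leq C_\e e^{\e D/2}\|F\|_\cR .
\]
Apply this to each $F_j$ in \eqref{e:rep}, and use \eqref{e:sum} and \eqref{e:norm3}. We get
\[
|\psi_\mu(\la)|\leq C_\e e^{\e M/2}(eM)^{\varpi}.
\]
Finally, $\varpi\log(eM)\leq C_\e MN^{-1/10}\log N$, which is at most $\e M/2$ for large $N$.
\end{proof}

\subsection{High degrees}\label{s:high}

Consider the arcs of length $\theta$ centered at $y_1(\la),\dots,y_n(\la)$ in $\bR/L\bZ$. Their complement splits into $k$ arcs of length one. Let $y_1',\dots,y_k'$ be the centers of these holes, and put $z_j'=\sq^{y_j'}$. Integrating $\sq^{lx}$ over the whole circle gives
\begin{equation}\label{e:holes}
S(\theta l)\,p_l(z)+S(l)\,p_l(z')=0,\qquad l\neq0.
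\end{equation}
This relation turns the dual Cauchy identity into a sum of squares.

\begin{lemma}\label{l:cauchy}
For every $\la\in\bA$ and every $r$,
\[
\sum_{\nu}r^{|\nu|}B_\nu\,|P_\nu(z)|^2=\prod_{i=1}^n\prod_{j=1}^k\big(1-rz_i\bar z_j'\big),
\]
where $\nu$ runs over the partitions with at most $n$ rows and $k$ columns.
\end{lemma}

\begin{proof}
For fixed $n,k,\la$, both sides are continuous in $\theta$. So we may take $\theta$ irrational, and then $\sq^l\neq1$ and $\st^l\neq1$ for all $l\neq0$. By \eqref{e:holes}, the alphabet $Z=-(\st/\sq)^{1/2}\bar z'$ satisfies
\[
p_l(Z)=(-1)^{l-1}\frac{1-\st^l}{1-\sq^l}\,p_l(\bar z).
\]
Macdonald's duality \cite[VI.5]{M} then gives
\[
P_{\nu'}(Z;\st,\sq)=Q_\nu(\bar z;\sq,\st)=(\st/\sq)^{|\nu|/2}B_\nu P_\nu(\bar z).
\]
Since $P_\nu$ has real coefficients, this says $P_{\nu'}(\bar z';\st,\sq)=(-1)^{|\nu|}B_\nu\overline{P_\nu(z)}$. Insert it into the dual Cauchy identity
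\[
\prod_{i,j}(1-rz_i\bar z_j')=\sum_\nu(-r)^{|\nu|}P_\nu(z;\sq,\st)P_{\nu'}(\bar z';\st,\sq).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bound} for $M>N^{9/10}$]
We first relabel $\mu$ so that it becomes a small partition. Let $D\leq\sqrt M$ be the side of the Durfee square of $\mu^-$, so that $\mu^-_{D+1}\leq D$, and $\mu^-_D\geq D$ if $D\geq1$. Then
\[
\nu=\sR^D\mu=(k+D-\mu_D^-,\dots,k+D-\mu_1^-,\ \mu_1+D,\dots,\mu_{n-D}+D)
\]
is a partition in the $n\times k$ box. It has $|\nu|=|\mu|+DN\leq2N\sqrt M$, and $\psi_\nu=\psi_\mu$.

Next we estimate $R_\nu$. The logarithm of one of its factors is at most $C/d$ in absolute value, where $d$ is the distance from the arguments of its sines to $\{0,L\}$. Along a row or a column of $\nu$ the arguments form an arithmetic progression, so the total is at most $C\log N$. The diagram is covered by at most $\sqrt{|\nu|}$ rows and as many columns. Hence
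\begin{equation}\label{e:R}
|\log R_\nu|\leq C\sqrt{|\nu|}\,\log N\leq CN^{1/2}M^{1/4}\log N .
\end{equation}

In any arc, the number of holes plus $\theta$ times the number of particles equals the length up to $\OO(1)$. By \eqref{e:flat}, both $z$ and $z'$ therefore have discrepancy $\OO(N^{1/8})$. Parseval's identity gives
\[
\sum_{l\geq1}\frac{|p_l(z)|^2+|p_l(z')|^2}{l^2}\leq CN^{1/4}.
\]
For $r=e^{-\eta}$, the right side of Lemma \ref{l:cauchy} is thus at most
\[
\exp\Big(\sum_{l\geq1}\frac{e^{-\eta l}}{l}|p_l(z)||p_l(z')|\Big)\leq\exp\big(CN^{1/4}/\eta\big).
\]
All terms on the left side are nonnegative, and we keep only the one indexed by $\nu$. With \eqref{e:norm2} this gives
\[
|\psi_\mu(\la)|^2=\frac{B_\nu|P_\nu(z)|^2}{R_\nu}\leq R_\nu^{-1}\exp\big(2\eta N\sqrt M+CN^{1/4}/\eta\big).
\]
Choose $\eta=N^{-3/8}M^{-1/4}$ and use \eqref{e:R}. Since $M>N^{9/10}$, we conclude that
\[
|\psi_\mu(\la)|^2\leq\exp\big(CN^{5/8}M^{1/4}\big)\leq\exp\big(CMN^{-1/20}\big).\qedhere
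\]
\end{proof}

\section{Convergence to the Gaussian free field}\label{s:clt}

\subsection{The limiting process}

Let $\mathcal Y$ be a real Brownian motion with variance $K\sigma/\pi$ per unit time. Let $\Xi_l$, $l\geq1$, be independent complex Ornstein--Uhlenbeck processes, independent of $\mathcal Y$, with drift $-2\pi l\omega\,\Xi_l$ and invariant law $\Gamma$. Define a field $X$ through its Fourier coefficients,
\[
\hat X(0,s)=\mathcal Y(s),\qquad \hat X(l,s)=\overline{\hat X(-l,s)}=\frac{\Lambda\,\Xi_l(s)}{2\pi\ri l}\quad(l\geq1).
\]

\begin{lemma}\label{l:GFF}
Conditioned, mode by mode, to equal $f_0$ at time $0$ and $f_1$ at time $\tau$, the field $X$ has the law of $\mathfrak h+\sqrt{K/\pi}\,\fG$. If instead $\mathcal Y$ is a Brownian bridge from $0$ to $0$, and each $\Xi_l$ is sampled from its normalized loop measure of length $\tau$, then $X$ has the law of $\sqrt{K/\pi}\,\fG^{\rm per}$ modulo constants.
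\end{lemma}

\begin{proof}
The mode $\hat X(l,\cdot)$ has stationary variance $K/(4\pi^2l)$. So its driving noise has variance $K\sigma/\pi$ per unit time. Up to a term depending only on the endpoints, its Gaussian action is
\[
\frac{\pi}{K\sigma}\int_0^\tau\big|(\del_s+2\pi l\omega)\hat X\big|^2\rd s
=\frac\pi K\int_0^\tau\Big(4\pi^2l^2\sigma|\hat X|^2+\sigma^{-1}\big|(\del_s-2\pi\ri lb)\hat X\big|^2\Big)\rd s .
\]
The right side is the contribution of the modes $\pm l$ to $(\pi/2K)\mathcal E(X)$. The action of $\mathcal Y$ is the contribution of the mode $0$. The endpoint term is constant for bridges and vanishes for loops. So in each case the means and the Cameron--Martin norms agree.
\end{proof}

Let $\mathcal H=L^2(\bR/\bZ)\otimes L^2(\Gamma)$, with orthonormal basis $e^{2\pi\ri my}\Psi_{\mu^+,\mu^-}(\xi)$. The operator
\[
\mathcal T_s^\kappa F(y,\xi)=\bE_{y,\xi}\Big[e^{\ri\kappa(\mathcal Y(s)-y)}F(\mathcal Y(s),\Xi(s))\Big]
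\]
is diagonal in this basis, because $\Psi_{\mu^+,\mu^-}$ is a Wick polynomial of bidegree $(|\mu^+|,|\mu^-|)$. Its eigenvalues are exactly the limits in Proposition \ref{p:ev}(ii).

We embed $L^2(\bW,\bm\pi)$ isometrically in $\mathcal H$ by $\psi_\mu\mapsto e^{2\pi\ri my}\Psi_{\mu^+,\mu^-}$. Operators on $L^2(\bW,\bm\pi)$ are extended by zero on the orthogonal complement.

For a smooth real $g$ with mean zero, let $U_N(g)$ be multiplication by $e^{\ri\int gh}$ on $L^2(\bW,\bm\pi)$. Let $U(g)$ be multiplication by $e^{\ri\int gX}$ on $\mathcal H$.

\begin{proposition}\label{p:U}
$U_N(g)\to U(g)$ strongly.
\end{proposition}

\begin{proof}
Fix $m$ and a polynomial $F$ in the power sums. By Proposition \ref{p:limit}, the expansion of $e^{2\pi\ri m|\la|/N}F$ in the basis $\psi_\mu$ has a bounded number of terms. Its coefficients converge to those of $e^{2\pi\ri my}F$ in the basis of $\mathcal H$. The coefficient of the constant function is the expectation. So under $\bm\pi$, the family $(e^{2\pi\ri|\la|/N},p_1,p_2,\dots)$ converges in moments, and hence in law, to $(e^{2\pi\ri y},\xi_1,\xi_2,\dots)$.

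Let $l\leq N^{2/3}$, and expand $p_l$ in the $P_\nu$ with $|\nu|=l$. These are orthogonal both under $\bm\pi$ and in $\cR$. By \eqref{e:norm2}, the two squared norms differ by the factor $R_\nu=1+\oo(1)$. Therefore $\bE_{\bm\pi}|p_l|^2\leq Cl$. The Erd\H os--Tur\'an inequality gives
\[
\bE_{\bm\pi}\|\delta\|\leq C\Big(N^{1/3}+\sum_{l\leq N^{2/3}}\frac{\bE_{\bm\pi}|p_l|}{l}\Big)\leq CN^{1/3}.
\]
So the error in the first formula of \eqref{e:hp} tends to zero in probability. The main term there is a series in the $p_l$ with rapidly decaying coefficients. Using $|p_l|\leq n$ for $l>N^{2/3}$, we have $\bE_{\bm\pi}|p_l|\leq Cl^{3/2}$ for all $l\geq1$, which controls the tail of the series. Hence $\int gh$ converges in law to $\int gX$, jointly with the variables above.

Each product $\psi_\mu\bar\psi_{\mu'}$ has bounded second moment, so all matrix elements of $U_N(g)$ converge to those of $U(g)$. A sequence of contractions that converges weakly to a unitary operator converges strongly.
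\end{proof}

Fix times $0=t_0<t_1<\dots<t_r<t_{r+1}=T$, with $r\geq1$ and $t_i/N\to s_i$ distinct. Fix smooth $g_1,\dots,g_r$ with mean zero, and real numbers $\kappa_0,\dots,\kappa_r$. The joint law of the integrals $\int g_ih(\cdot,t_i)$ and the increments of the mean height is determined by the observables
\[
\mathcal O=\exp\Big\{\ri\sum_{i=1}^r\int g_ih(\cdot,t_i)+\ri\sum_{i=0}^r\kappa_i\big(\hat h(0,t_{i+1})-\hat h(0,t_i)\big)\Big\}.
\]
We write $\mathcal O_\infty$ for the same expression with $X$ in place of $h$. By the Markov property, $\mathcal O$ corresponds to the operator
\[
\mathcal A_N=\sT^{\kappa_0}_{t_1}\,U_N(g_1)\,\sT^{\kappa_1}_{t_2-t_1}\cdots U_N(g_r)\,\sT^{\kappa_r}_{T-t_r}.
\]
Let $\mathcal A$ be the analogous product of the operators $\mathcal T$ and $U$.

It suffices to argue along subsequences on which each $vt_i/N$ converges modulo $1$, since the limits will not depend on the subsequence. The number of pairs $(\mu^+,\mu^-)$ of degree $M$ is at most $e^{C\sqrt M}$. So by Proposition \ref{p:ev}, each factor $\sT$ in $\mathcal A_N$ converges in trace norm to the corresponding $\mathcal T$, composed with a rotation of the variable $y$. These rotations commute with all the operators $\mathcal T$ and $U$. Their total angle is the limit of $vT/N$ modulo $1$.

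\subsection{Bridges}

\begin{proof}[Proof of Theorems \ref{t:bridge} and \ref{t:LLT}]
Put $\bm\delta_{\bma}=\bm 1_{\bma}/\bm\pi(\bma)=\sum_\mu\overline{\psi_\mu(\bma)}\,\psi_\mu$, and define $\bm\delta_{\bmb}$ likewise. Then
\begin{equation}\label{e:matrix}
\frac{\bE_{\bma}\big[\mathcal O;\ \la(T)\in\sR^\bZ\bmb\big]}{\bm\pi(\bmb)}
=\Big\langle U_N(g_1)\,\sT^{\kappa_1}_{t_2-t_1}\cdots U_N(g_r)\,\sT^{\kappa_r}_{T-t_r}\bm\delta_{\bmb},\ (\sT^{\kappa_0}_{t_1})^*\bm\delta_{\bma}\Big\rangle .
\end{equation}
Consider the two vectors $\sT^{\kappa_r}_{T-t_r}\bm\delta_{\bmb}$ and $(\sT^{\kappa_0}_{t_1})^*\bm\delta_{\bma}$. By Propositions \ref{p:ev}(i) and \ref{p:bound}, with $\e$ small, their coefficients are bounded by $Ce^{-c(m^2+\deg\mu)}$. Each coefficient converges, by Propositions \ref{p:ev}(ii) and \ref{p:limit} and the convergence of the power sums of $\bma$ and $\bmb$. So both vectors converge in the norm of $\mathcal H$. Together with Proposition \ref{p:U}, this lets us pass to the limit in \eqref{e:matrix}.

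We have $|\bma|/N=\hat f_0^N(0)$ and $|\bmb|/N=\hat f_1^N(0)+vT/N$. The last term cancels the total rotation. So the limit of \eqref{e:matrix} is the integral kernel of $\mathcal A$, evaluated at the two points where $X=f_0$ and $X=f_1$.

We now identify this kernel. In the variable $\xi$, Mehler's formula identifies the eigenfunction expansion of $\mathcal T^\kappa_s$ with the transition density of $\Xi$ relative to $\Gamma$. Over the whole interval this density is $\mathcal M(f_0,f_1)$. The product defining it converges to a positive number, because the $\hat f_i(l)$ grow at most polynomially. In the variable $y$, Poisson summation identifies the expansion with a sum, over the lifts of the endpoint to $\bR$, of the Gaussian density of $\mathcal Y$ times the twist. Therefore \eqref{e:matrix} converges to
\[
\mathcal M(f_0,f_1)\sum_{w\in\bZ}\mathfrak g\big(w+\hat f_1(0)-\hat f_0(0)\big)\ \bE\big[\mathcal O_\infty\,\big|\,X(\cdot,0)=f_0,\ X(\cdot,\tau)=f_1+w\big].
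\]

Taking $\mathcal O=1$ gives the convergence of the total mass. L\'evy's continuity theorem then gives convergence in law, conditionally on $\la(T)\in\sR^\bZ\bmb$. On the event $\la(T)=\sR^w\bmb$, the total increment of the mean height is $w+\hat f_1^N(0)-\hat f_0^N(0)$. Since $w$ is an integer, its law converges in $\ell^1(\bZ)$, which proves Theorem \ref{t:LLT}. The conditional law given $w=0$ converges as well. By Lemma \ref{l:GFF}, this proves Theorem \ref{t:bridge}.
\end{proof}

\subsection{The torus}

\begin{proof}[Proof of Theorem \ref{t:torus}]
The total weight of the periodic trajectories, with $\mathcal O$ inserted, is $\operatorname{tr}\mathcal A_N$. The factors $\sT$ converge in trace norm, and the factors $U_N$ are contractions that converge strongly. So $\operatorname{tr}\mathcal A_N$ converges to the trace of $\mathcal A$ composed with the rotation of $y$ by $\chi$.

This trace factorizes over the Fourier modes. For $l\geq1$ it is an integral against the loop measure of $\Xi_l$, whose total mass is
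\[
\sum_{a,a'\geq0}r_l^{\,a}\,\bar r_l^{\,a'}=|1-r_l|^{-2}.
\]
For the mode $0$, Poisson summation gives a sum over $w\in\bZ$ of Brownian bridges with total increment $w-\chi$ and mass $\mathfrak g(w-\chi)$. Taking $\mathcal O=1$ gives the limit of $Z_N$.

In the discrete model, the total increment of the mean height is $W-vT/N$. So $W-w_N$ converges to the stated law, jointly with the field. Subtracting the linear interpolation from the mode $0$ leaves a Brownian bridge from $0$ to $0$. This bridge and the loops $\Xi_l$ are independent of $w$. Lemma \ref{l:GFF} identifies the resulting field with $\sqrt{K/\pi}\,\fG^{\rm per}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARV} A. Ahn, M. Russkikh and R. Van Peski, Lozenge tilings and the Gaussian free field on a cylinder, arXiv:2105.00551.
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, Conformal invariance of the six-vertex model's height function, arXiv:2610.07454.
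\bibitem{AMOS} H. Awata, Y. Matsuo, S. Odake and J. Shiraishi, Collective field theory, Calogero--Sutherland model and generalized matrix models, Phys. Lett. B 347 (1995).
\bibitem{BGG} A. Borodin, V. Gorin and A. Guionnet, Gaussian asymptotics of discrete $\beta$-ensembles, Publ. Math. IH\'ES 125 (2017).
\bibitem{BoGG} G. Borot, V. Gorin and A. Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.
\bibitem{BdT} C. Boutillier and B. de Tili\`ere, Loop statistics in the toroidal honeycomb dimer model, Ann. Probab. 37 (2009).
\bibitem{vDV} J. F. van Diejen and L. Vinet, The quantum dynamics of the compactified trigonometric Ruijsenaars--Schneider model, Comm. Math. Phys. 197 (1998), arXiv:math/9709221.
\bibitem{DK} E. Dimitrov and A. Knizel, Asymptotics of discrete $\beta$-corners processes via two-level discrete loop equations, arXiv:1905.02338.
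\bibitem{D} J. Dub\'edat, Dimers and families of Cauchy--Riemann operators I, J. Amer. Math. Soc. 28 (2015).
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$, arXiv:2603.06268.
\bibitem{GMT} A. Giuliani, V. Mastropietro and F. L. Toninelli, Height fluctuations in interacting dimers, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).
\bibitem{GH} V. Gorin and J. Huang, Dynamical loop equation, arXiv:2205.15785.
\bibitem{GS} V. Gorin and M. Shkolnikov, Multilevel Dyson Brownian motions via Jack polynomials, Probab. Theory Related Fields 163 (2015).
\bibitem{Ha} F. D. M. Haldane, `Luttinger liquid theory' of one-dimensional quantum fluids I, J. Phys. C 14 (1981).
\bibitem{H} J. Huang, $\beta$-nonintersecting Poisson random walks: law of large numbers and central limit theorems, arXiv preprint (2017).
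\bibitem{H2} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{JM} T. Jiang and S. Matsumoto, Moments of traces of circular beta-ensembles, Ann. Probab. 43 (2015).
\bibitem{KY} N. Kawakami and S.-K. Yang, Finite-size scaling in one-dimensional quantum liquid with long-range interaction, Phys. Rev. Lett. 67 (1991).
\bibitem{K} R. Kenyon, Height fluctuations in the honeycomb dimer model, Comm. Math. Phys. 281 (2008).
\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).
\bibitem{M} I. G. Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed., Oxford University Press, 1995.
\bibitem{Oh} Y. Ohkubo, Existence and orthogonality of generalized Jack polynomials and its $q$-deformation, arXiv:1404.5401.
\bibitem{O1} OpenAI, The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$, preprint (2026), github.com/openai/math.
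\bibitem{O2} OpenAI, Gaussian free-field limits of weighted integer Lipschitz heights, preprint (2026), github.com/openai/math.
\bibitem{P} L. Petrov, Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field, Ann. Probab. 43 (2015).
\bibitem{SV} A. N. Sergeev and A. P. Veselov, Jack--Laurent symmetric functions, arXiv:1310.2462.
\bibitem{Sh} J. Shiraishi, A family of integral transformations and basic hypergeometric series, Comm. Math. Phys. 263 (2006).
\end{thebibliography}

\end{document}
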